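# Orientations and the Arnold conjecture for Lagrangian intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the least number of points in which a simply connected Lagrangian of dimension at least seven, bounding no disk of non-zero area or Maslov index, can meet a Hamiltonian image of itself transversally. It is the Morse number if Floer trajectories can be coherently oriented, and the sum of the mod 2 Betti numbers if they cannot. As a result, the Arnold conjecture for Lagrangians with $\pi_2(M,L)=0$ fails in its Morse form, in its Lusternik–Schnirelmann form, and in its homological form over every field of odd characteristic.

**Contents**

1. Introduction
2. Orientations for Floer trajectories
3. Functions with degenerate critical sets
4. Cancellation of Lagrangian intersections
5. Examples

## 1. Introduction

Let $L$ be a closed Lagrangian submanifold of a symplectic manifold $(M,\omega)$, bounding no disk of non-zero area. The Lagrangian form of Arnold's conjecture predicts that a Hamiltonian image of $L$ meets $L$ in at least as many points as a function on $L$ must have critical points. For transverse intersections, the function is taken to be Morse. Floer [F1] proved a lower bound by the sum of the mod 2 Betti numbers, and Floer [F2] and Hofer [Ho] proved one by the mod 2 cup-length. For the zero section of a cotangent bundle, any coefficients may be used [LS], [EG]. In general, other coefficients require orientations on the spaces of Floer trajectories, which come from a relative spin structure as in Fukaya–Oh–Ohta–Ono [FOOO] and Wehrheim–Woodward [WW]. This leaves open whether an orientation hypothesis is needed for the inequalities themselves or only for their proofs. In this paper we show that it is needed, and we find what is true without it.

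The main result is the following. Let $\operatorname{int}(L)$ be the least number of points of $L\cap\varphi(L)$, over compactly supported Hamiltonian diffeomorphisms $\varphi$ for which the intersection is transverse. Let $\operatorname{Mor}(L)$ be the least number of critical points of a Morse function on $L$, and for a field $\Bbbk$ let
$$b_*(L;\Bbbk)=\sum_i\dim H_i(L;\Bbbk).$$
We call $L$ *anomalous* if there is a class $S\in\pi_2(L)$ that is null-homotopic in $M$ and has $w_2(TL)(S)\neq0$. A relatively spin Lagrangian is not anomalous.

**Theorem 1.1.** *Let $M$ be closed or convex at infinity. Let $L\subset M$ be a closed simply connected Lagrangian of dimension $n\ge7$ such that $\omega$ vanishes on $\pi_2(M,L)$.*

*(a) If $L$ is not anomalous, then $\operatorname{int}(L)\ge b_*(L;\Bbbk)$ for every field $\Bbbk$. If the Maslov index also vanishes on $\pi_2(M,L)$, then $\operatorname{int}(L)=\operatorname{Mor}(L)$.*

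*(b) If $L$ is anomalous, then $\operatorname{int}(L)=b_*(L;\mathbb Z_2)$.*

In particular, odd torsion in the homology of an anomalous Lagrangian forces no intersection points at all.

**Corollary 1.2.** *Let $p$ be an odd prime, $r\ge1$ and $n\ge7$. There exist a closed projective manifold $M$ of complex dimension $n$, a closed simply connected Lagrangian $L\subset M$ with $\pi_2(M,L)=0$, and a Hamiltonian diffeomorphism $\varphi$, such that $\varphi(L)$ meets $L$ transversally in exactly four points and*
$$b_*(L;\mathbb Z_p)=4+4r .$$
*If $n\ge 6r+2$, one may arrange instead that the $\mathbb Z_p$ cup-length of $L$ is at least $r$, so that every smooth function on $L$ has more than $r$ critical points.*

There are also examples with $L$ exact in a Weinstein manifold; see Remark 5.2.1.

The isotopy in part (b) is constructed as follows. In [WW], the sign of a trajectory is determined by stable trivializations of its boundary conditions, and changing one trivialization reverses the sign. We realize this change geometrically. An odd torsion summand of $H_*(L)$ corresponds to two critical points joined by an odd number of gradient trajectories. We first collapse these to a graph of critical points lying on a single level. A shear fixing $L$ then reverses the signs of any chosen edges, so that, for example, $1+1+1$ becomes $1+1-1$. The shear also changes the framings along the loops of the graph. To cancel the critical points, these loops must be capped by disks in the two Lagrangians with matching framings, and the anomalous sphere is what allows the framings to be matched. Holomorphic curves play no part in this construction, which works in any symplectic manifold (Theorem 4.4.1).

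Part (a) is essentially known, and we include a proof for comparison. The condition of not being anomalous is the orientation assumption of Zapolsky [Za]. Rezchikov [Re] defined an integral Floer theory without relative Pin structures, using twisted chains on loop spaces. Hirschi–Porcelli [HP] proved cup-length bounds in generalized cohomology theories under orientation hypotheses. The dependence of local Floer homology on spin structures appears in Schmäschke's extension [Sch] of Poźniak's work [Po] on clean intersections. For Lagrangian *immersions*, Arnold-type bounds on double points were disproved by Ekholm–Eliashberg–Murphy–Smith [EEMS]; here all Lagrangians remain embedded. To our knowledge, part (b) and Corollary 1.2 are new. We do not treat dimensions below seven or non-trivial fundamental groups.

## 2. Orientations for Floer trajectories

In this section we recall the orientation rules and prove part (a) of Theorem 1.1.

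### 2.1. Determinant lines and stable trivializations

**Remark 2.1.1.** Let $D$ be a real Cauchy–Riemann operator on the disk with an oriented totally real boundary condition.

(a) (Orientations) A stable trivialization of the boundary condition determines an orientation of $\det(D)$, continuously in families [WW, §4.1].

(b) (Change of trivialization) The two stable trivializations determine opposite orientations [FOOO, Proposition 8.1.16].

(c) (Gluing) Operators on surfaces with strip-like ends are oriented by closing off the ends with oriented caps. Gluing at ends or at boundary nodes acts on the orientations by universal signs [WW, §§4.2, 4.3].

### 2.2. The lower bounds

Let $b_j$ be the rank of $H_j(L;\mathbb Z)$, and $t_j$ the least number of generators of its torsion subgroup. For $L$ closed and simply connected of dimension at least six, Smale [Sm, Theorem 6.1] constructs a Morse function with $b_j+t_j+t_{j-1}$ critical points of index $j$. Thus
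$$\operatorname{Mor}(L)=\sum_j(b_j+2t_j).$$

*Proof of Theorem 1.1 (a).*

*Step 1: Coefficients.* Since $L$ is simply connected, the group $\pi_2(M)$ does not depend on the choice of a base point in $L$. By hypothesis, $w_2$ descends to the image of $\pi_2(L)$ in $\pi_2(M)$. The group of all roots of unity is divisible, so there is a character $\theta$ of $\pi_2(M)$ with values in this group such that
$$\theta(S)=(-1)^{w_2(S)},\qquad S\in\pi_2(L).$$
Let $R\subset\mathbb C$ be the ring generated by the roots of unity.

*Step 2: Weights.* The Floer complex is generated over $R$ by the Hamiltonian chords of $L$ that are trivial in $\pi_1(M,L)$. These correspond to a subset of $L\cap\varphi(L)$. For each generator choose a capping half-disk and an orientation of its determinant line.

A rigid Floer trajectory $u$, closed off by the two caps, gives a disk with boundary in $L$. Choose a null-homotopy $\Delta$ of its boundary in $L$. The trivialization of $TL$ over $\Delta$ determines a sign $\epsilon(u,\Delta)$, and the union of the two disks is a class $A(u,\Delta)\in\pi_2(M)$. We count $u$ with weight
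$$\epsilon(u,\Delta)\,\theta(A(u,\Delta)).$$
Changing $\Delta$ by a sphere $S$ multiplies both factors by $(-1)^{w_2(S)}$, by Remark 2.1.1 (b). So the weight is independent of $\Delta$. The classes $A$ add under gluing, and the signs obey Remark 2.1.1 (c).

Floer's arguments therefore apply. We obtain a complex $C$ of free $R$-modules, independent of the Hamiltonian up to chain homotopy equivalence. For a small Morse function with constant caps one may take $A=0$, and $C$ is the Morse complex tensored with $R$.

*Step 3: Counting.* The ring $R$ maps to a field of each characteristic, which proves the first claim.

If the Maslov index vanishes, then $C$ is $\mathbb Z$-graded. Let $r_j$ be the rank of $\partial:C_{j+1}\to C_j$, and let $r_j(p)$ be its rank modulo a maximal ideal containing the prime $p$. Then
$$\operatorname{rank}C_j=b_j+r_j+r_{j-1}.$$
Comparing homology in characteristics $0$ and $p$ shows, by induction on $j$, that $r_j-r_j(p)$ is the number of cyclic $p$-primary summands of $H_j(L;\mathbb Z)$. Hence $r_j\ge t_j$, and $C$ has at least $\operatorname{Mor}(L)$ generators. The reverse inequality follows by taking the graph of the differential of a small Morse function. ∎

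## 3. Functions with degenerate critical sets

In this section we concentrate the odd torsion of $L$ on graphs of critical points. A *sign system* is a local system of infinite cyclic groups, and $o(E)$ denotes the sign system of orientations of a vector bundle $E$.

### 3.1. Local homology

**Definition 3.1.1.** (Blocks) Let $F$ be a smooth function whose critical set $\Theta$ is compact and contained in $F^{-1}(0)$. A compact neighborhood $K$ of $\Theta$, possibly with corners, is *adapted* if $0$ is a regular value of $F$ on each boundary stratum of $K$. For small $\delta>0$, the *block*
$$N=K\cap\{|F|\le\delta\}$$
is a cobordism between $N_\pm=K\cap\{F=\pm\delta\}$. The rest of its boundary, the *side*, is a product on which $F$ is the projection to $[-\delta,\delta]$. The *local homology* of $F$ with coefficients in a sign system $\chi$ is
$$H_*(F;\chi)=H_*(N,N_-;\chi).$$

**Remark 3.1.2.** The pair $(N,N_-)$ is an index pair for a downward gradient flow of $F$. So local homology is independent of $K$ and $\delta$, and has the usual properties of the Conley index [Co], [Sa].

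(a) (Morse complex) Let $\xi$ be a vector field with $\xi F>0$ away from $\Theta$. Suppose that $\Theta$ consists of two hyperbolic zeros of $\xi$ of consecutive indices, together with finitely many transversally cut out trajectories joining them. Linear interpolation between $\xi$ and a gradient of $F$ is a continuation with invariant set $\Theta$. Hence $H_*(F;\chi)$ is the homology of a complex $\mathbb Z\to\mathbb Z$. The differential is the sum, over the trajectories, of their signs times the holonomies of $\chi$.

(b) (Thom isomorphism) If $F=g+\frac12(|e'|^2-|e|^2)$ on a Euclidean bundle $E\oplus E'$ over the domain of $g$, then
$$H_*(F;\chi)\cong H_{*-\operatorname{rank}E}(g;\chi\otimes o(E)).$$

**Definition 3.1.3.** (Split form) Let $\Theta$ be a connected finite graph in an $n$-manifold. A function $F$ is *split along* $\Theta$ if there is a three-dimensional submanifold $B$ that deformation retracts to $\Theta$, with a tubular neighborhood modelled on a Euclidean bundle $\nu=E\oplus E'$, in which
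$$F(q,e,e')=g(q)+\tfrac12\big(|e'|^2-|e|^2\big),\qquad q\in B,$$
near $\Theta$. Here $g$ is required to have critical set $\Theta$ and to vanish on $\Theta$. We call $(g,\nu)$ the *base* of $F$, and $E$ its *negative bundle*.

**Lemma 3.1.4.** (Fundamental groups of blocks) *Suppose that $F$ is split along $\Theta$ and that $E,E'$ have rank at least two. There are arbitrarily small adapted regular neighborhoods $K$ of $\Theta$ with the following property. The spaces $N,N_-,N_+$ are connected, and $\partial K\cap F^{-1}(0)$ has a connected face $T$ whose fundamental group surjects onto each of $\pi_1(N),\pi_1(N_-),\pi_1(N_+)$. Here $T$ is moved into $N_\pm$ along the side.*

*Proof.* Choose a small radius $\rho$. Then choose a regular neighborhood $B_0\subset B$ of $\Theta$ on which $|g|<\rho^2/4$, with boundary transverse to $g^{-1}(0)$. The disk bundle $K$ of radius $\rho$ in $\nu|_{B_0}$ is adapted. The part $T$ of its sphere bundle on which $F=0$ is diffeomorphic to $S(E)\times_{B_0}S(E')$, and so is connected.

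The subsets $\{e=0\}$ and $\{e'=0\}$ of $N$, and of $N_\pm$, are submanifolds of codimension at least two. On their complement we may increase $|e|$ and $|e'|$ until we reach the sphere bundle, keeping fixed $q$, $F$ and the directions of $e,e'$. This retracts the complement in $N$ onto $T\times[-\delta,\delta]$, and the complement in $N_\pm$ onto $T\times\{\pm\delta\}$. The claims follow by general position. ∎

### 3.2. The collapsing-a-pair construction

**Proposition 3.2.1.** *Let $L$ be a closed simply connected manifold of dimension $n\ge6$. There is a function $f$ on $L$ whose critical set consists of $b_*(L;\mathbb Z_2)$ non-degenerate points and finitely many disjoint connected graphs. Near each graph, $f$ is a constant plus a split function whose base $(g,\nu)$ satisfies*
$$H_*(g;\chi)=0$$
*for some sign system $\chi$.*

*Proof.*

*Step 1: Separating the odd pairs.* Start with Smale's minimal Morse function $f_0$ and an upward gradient-like vector field $\xi$. By handle slides and the Whitney trick [Mi, §§6, 7], we may assume that the Morse differential is in Smith normal form, and that the number of trajectories between critical points of consecutive indices is the absolute value of the corresponding matrix entry.

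The non-zero entries come from pairs $(x,y)$ of indices $k+1,k$ with $\partial x=\pm my$. Here $2\le k\le n-3$, since these are the only degrees in which $H_*(L)$ can have torsion. Call the pair *odd* if $m$ is odd. Exactly $b_*(L;\mathbb Z_2)$ critical points belong to no odd pair.

By rearrangement [Mi, Theorem 4.1], we may assume that the odd pairs lie in disjoint slabs $W=f_0^{-1}[c_-,c_+]$, each containing no other critical point. We modify $f_0$ in each slab separately. Let $\Theta\subset W$ be the graph formed by $x$, $y$ and the $m$ trajectories between them.

*Step 2: A function with critical set $\Theta$.* Choose Morse coordinates
$$(z,s,u,w)\in\mathbb C\times\mathbb R\times\mathbb R^{k-1}\times\mathbb R^{n-k-2}\ \text{ at }x,$$
$$(s',z',u',w')\in\mathbb R\times\mathbb C\times\mathbb R^{k-1}\times\mathbb R^{n-k-2}\ \text{ at }y.$$
We may take $\xi$ to multiply the coordinates $z,u,s',u'$ by $-1$, and the others by $+1$. The edges approach $x$ along $m$ rays in the $(z,u)$-space. Any $m$ points of $S^k$ can be moved to any other $m$ points by an isotopy. So after altering $\xi$ just below $x$, as in [Mi, Lemma 4.7], the rays are $\{z^m\in[0,\infty),\,u=0\}$. We arrange the same for $z'$ at $y$, and extend both sets of coordinates along the edges by the flow.

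Define a smooth function on $\mathbb C$ by
$$\sigma(re^{i\vartheta})=e^{-1/r}(1-\cos m\vartheta).$$
For $\epsilon>0$ let
$$h_x=s^2+|w|^2-\epsilon\big(\sigma(z)+|u|^2\big),\qquad h_y=-s'^2-|u'|^2+\epsilon\big(\sigma(z')+|w'|^2\big).$$
Both functions vanish on $\Theta$, together with their differentials. Their derivatives along $\xi$ are positive away from $\Theta$. Near a compact part of an open edge, these derivatives are bounded below by a multiple of the squared distance to the edge.

Let $\beta$ be a non-decreasing function of $f_0$, equal to $0$ near $y$ and to $1$ near $x$. Put
$$h=(1-\beta)h_y+\beta h_x .$$
By transversality of the stable and unstable manifolds, $(s,w,s',u')$ are coordinates normal to each open edge. So for small $\epsilon$ we have $h_x\ge h_y$ near the part of $\Theta$ where $\beta$ varies. Therefore
$$\xi h=(1-\beta)\,\xi h_y+\beta\,\xi h_x+(\xi\beta)(h_x-h_y)$$
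is positive on a punctured neighborhood of $\Theta$, with the same quadratic lower bound along the edges. In particular the critical set of $h$ is $\Theta$.

*Step 3: Splitting.* In flow-box coordinates along an edge, the normal Hessians of $h$ form a strictly increasing family of quadratic forms on $\mathbb R^{n-1}$, by the quadratic lower bound. Near both ends they are non-degenerate of index $k$. Hence they are non-degenerate of index $k$ throughout.

Consider the $(n-3)$-planes on which the Hessian is non-degenerate of index $k-1$. Near $x$ and $y$, the $(u,w)$-directions and the $(u',w')$-directions are such planes. At each point of an open edge the space of such planes is connected. So these two choices extend to a bundle $\nu$ of such planes along $\Theta$.

Choose a three-dimensional submanifold containing $\Theta$ and transverse to $\nu$, and a tubular neighborhood whose fibers are tangent to $\nu$ along $\Theta$. Near $\Theta$, the fiberwise critical points of $h$ form a section $B$ containing $\Theta$. By the Morse lemma with parameters, $h$ is split along $\Theta$, with $g=h|_B$. Denote its negative bundle by $E_0$.

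The holonomies of a sign system along the $m$ edges of $\Theta$ may be prescribed arbitrarily. Since $m$ is odd, there is a sign system $\chi_0$ for which the differential in Remark 3.1.2 (a) is $1$. Then $H_*(h;\chi_0)=0$. By Remark 3.1.2 (b),
$$H_*(g;\chi)=0,\qquad \chi=\chi_0\otimes o(E_0).$$

*Step 4: Extension to the slab.* Let $O$ be a small open neighborhood of $\Theta$. Let $\kappa$ be a cutoff function equal to $1$ on $O$ and supported in the domain of $h$.

The trajectory through any point of $W\setminus O$ leaves $W$ in forward or backward time. Using a flow box along that half-trajectory, we obtain a function that vanishes near $\Theta$, is non-decreasing along $\xi$, and has positive $\xi$-derivative at the given point. A finite sum $G$ of such functions has $\xi G\ge0$ on $W$ and $\xi G>0$ on $W\setminus O$. For small $\epsilon'>0$, the function
$$G'=G+\epsilon'\kappa h$$
satisfies $\xi G'>0$ on $W\setminus\Theta$ and equals $\epsilon'h$ near $\Theta$.

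Rescale $G'$ and add a constant, so that its values lie close to the middle of $[c_-,c_+]$. Near $\partial W$, interpolate from $G'$ to $f_0$ using a cutoff that is a monotone function of $f_0$ on each collar. The derivative along $\xi$ stays positive. The resulting function $f$ has the required properties. ∎

## 4. Cancellation of Lagrangian intersections

In this section we remove the graphs of Proposition 3.2.1 by Hamiltonian isotopies. We identify a neighborhood of $L_0=L$ in $M$ with a neighborhood of the zero section of $T^*L_0$.

### 4.1. The shearing construction

**Assumption 4.1.1.** The Lagrangian $L_0$ is closed, simply connected and anomalous, of dimension $n\ge7$. We have $L_1=\varphi_1(L_0)$ for a compactly supported Hamiltonian isotopy $\varphi_t$. The set $L_0\cap L_1$ is a finite disjoint union of points and graphs. One of these graphs, $\Theta$, is fixed pointwise by every $\varphi_t$. Near $\Theta$, the Lagrangian $L_1$ is the graph of $dF$, where $F$ is split along $\Theta$ with base $(g,\nu)$.

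**Lemma 4.1.2.** (Changing the negative bundle) *For any orthogonal splitting $\nu=E\oplus E'$, there is a Hamiltonian isotopy, supported near $\Theta$ and fixing $L_0$ pointwise, after which Assumption 4.1.1 holds with the same base and with negative bundle $E$.*

*Proof.* For a subbundle $\Lambda\subset\nu$, let $H_\Lambda$ be the function on the cotangent bundle of the total space of $\nu$ given by half the squared norm of the restriction of a covector to the vertical $\Lambda$-directions. Use a local orthonormal trivialization adapted to $\Lambda$, with coordinate $e$ on $\Lambda$ and dual coordinate $\zeta$. The flow of $H_\Lambda$ is
$$(e,\zeta)\mapsto(e+t\zeta,\zeta),$$
and it fixes the other coordinates. At time $\mp2$ it carries $\{\zeta=\pm e\}$ to $\{\zeta=\mp e\}$. So it reverses the sign of the term $\pm\frac12|e|^2$ in the function whose graph is $L_1$.

Apply this first to the old negative bundle, obtaining $g+\frac12|\cdot|^2$, and then to $E$. The function $H_\Lambda$ and its differential vanish on the zero section. Hence the flow still fixes $L_0$ pointwise after $H_\Lambda$ is cut off, and it is unchanged near $\Theta$. ∎

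**Remark 4.1.3.** (Effect on framings) The shear changes the identification of $L_1$ with $L_0$ near $\Theta$ by reflections in subbundles of $\nu$. Along a loop, reflection in a Möbius subbundle changes a framing by the generator of $\pi_1(O(n))$. So the shear reverses the sign of an edge at the cost of changing a stable trivialization, as Remark 2.1.1 (b) predicts. The proof below does not need to know which framings change, because the anomalous sphere can correct any of them.

### 4.2. The capping-off-loops construction

For a subset $Z$ of the domain of $F$, write
$$\Pi(Z)=\{\,t\,dF(z)\ :\ z\in Z,\ 0\le t\le1\,\}\subset T^*L_0 .$$

**Lemma 4.2.1.** (Making the block simply connected) *In Assumption 4.1.1, suppose that $E$ and $E'$ have rank at least two. After a Hamiltonian isotopy of $L_1$ supported away from $L_0$, the germ of $F$ has an extension with no new critical points, and an adapted neighborhood $K'\subset L_0$ meeting $L_1$ only in $\Theta$, such that:*

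*(a) the block $N'$ of $K'$ and its ends $N'_\pm$ are simply connected, and $H_*(N',N'_-;\mathbb Z)\cong H_*(F;\mathbb Z)$;*

*(b) in a neighborhood of $\Pi(K')$, the Lagrangian $L_1$ coincides with the graph of $dF$.*

*Proof.*

*Step 1: Disks in $L_0$.* Choose $K$ and $T$ as in Lemma 3.1.4, so small that $L_1$ coincides with the graph of $dF$ near $\Pi(K)$. Choose disjoint embedded loops $\ell_1,\dots,\ell_a$ in the interior of $T$ that normally generate $\pi_1(T)$.

Since $K$ is a regular neighborhood of a graph, its complement is simply connected. So the loops bound disjoint embedded disks $D_i\subset L_0\setminus\operatorname{int}K$. We take these to be transverse to $\partial K$, contained in $F^{-1}(0)$ near their boundaries, and disjoint from $L_0\cap L_1$.

Near $\ell_i$, the differential $dF$ is a nowhere vanishing section of the conormal bundle of $D_i$. It extends to such a section over $D_i$, since $\pi_1(S^{n-3})=0$. We keep the extension inside the Weinstein neighborhood. Hence $F$ extends, without new critical points and with $F|_{D_i}=0$, to a neighborhood of
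$$Z=K\cup D_1\cup\dots\cup D_a .$$
Write $\gamma=dF$, regarded as a Lagrangian embedding of this neighborhood into $M$. Near $K$ it takes values in $L_1$.

*Step 2: Disks in $L_1$.* We first show that $\gamma(\ell_i)$ bounds a disk in $L_1$ that is homotopic in $M$, relative to its boundary, to $\gamma(D_i)$. Choose an annulus $A\subset K$ joining $\ell_i$ to a loop in $\Theta$. The disk $\gamma(D_i\cup A)$ is homotopic relative to its boundary to $D_i\cup A$, through the maps $t\,dF$. It is therefore homotopic to $\varphi_1(D_i\cup A)\subset L_1$, because $\varphi_t$ fixes $\Theta$. Attaching $\gamma(A)$ in reverse gives the required disk $D_i'$.

A framing of $TL_0$ over $D_i$ gives, by $d\gamma$, a framing of $TL_1$ along $\gamma(\ell_i)$. The obstruction to extending it over $D'_i$ lies in $\pi_1(O(n))=\mathbb Z_2$. If it is non-zero, add to $D'_i$ the sphere $\varphi_1(S)$, where $S$ is null-homotopic in $M$ and $w_2(S)\ne0$. This removes the obstruction and does not change the homotopy class of $D'_i$ in $M$. This is the only use of the anomaly.

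By general position, we may take the disks $D'_i$ to be disjoint and embedded, to agree with $\gamma(D_i)$ near their boundaries, and to have interiors disjoint from $\gamma(K)$ and $L_0$. Since $\pi_1(O(n-2))\cong\pi_1(O(n))$, the normal framings extend as well. The tubular neighborhood theorem then gives an embedding $j$ of a neighborhood of $Z$ into $L_1$, equal to $\gamma$ near $K$, with $j(D_i)=D'_i$.

*Step 3: Moving $j$ to $\gamma$.* Over $D_i$, the differentials of $j$ and $\gamma$ define two maps to the bundle of Lagrangian frames of $TM$, and these agree near the boundary. Their difference is an element of $\pi_2$ of this bundle, and it projects to zero in $\pi_2(M)$. The fiber is homotopy equivalent to $U(n)$ and $\pi_2(U(n))=0$, so the difference vanishes. Thus $dj$ and $d\gamma$ are homotopic through Lagrangian monomorphisms, relative to a neighborhood of $K$.

We apply the relative one-parameter form of the Gromov–Lees $h$-principle [Gr], [Le], [EM]. It states that two Lagrangian immersions which agree near a closed set, and whose differentials are homotopic in this way, are joined by Lagrangian immersions fixed near that set. The condition on the relative class of $\omega$ is automatic, since this class is constant during the homotopy. We obtain Lagrangian immersions $j_t$ of a neighborhood of $Z$, with $j_0=j$, $j_1=\gamma$, and $j_t=\gamma$ near $K$.

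Locally supported exact deformations and reparametrizations can move the image of a point in any direction. We may therefore put the three-dimensional traces of the disks in general position. The set $L_0\cup\Pi(K)$ has dimension at most $n+1$, and
$$3+(n+1)<2n,\qquad 2+2+1<2n .$$
So we may assume that, for each $t$, the disks $j_t(D_i)$ are embedded and disjoint, with interiors disjoint from $L_0\cup\Pi(K)$. These conditions already hold for $t=0,1$ and near the boundaries of the disks. Then $j_t$ is an embedding on some neighborhood of $Z$.

The velocity of $j_t$ defines a closed one-form vanishing near $K$. Since $H^1(Z,K;\mathbb R)=0$, this form has a primitive vanishing near $K$. So near $Z$ the isotopy $j_t$ is induced by an ambient Hamiltonian isotopy, which we may take to be supported away from $L_0\cup\Pi(K)$. Apply it to $L_1$. Now $L_1$ contains the image under $\gamma$ of a neighborhood of $Z$.

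*Step 4: Removing the other sheets.* The set $(L_1\cap\Pi(Z))\setminus\gamma(Z)$ is compact. It lies in the three-dimensional set $\bigcup\Pi(D_i)$ and is disjoint from $L_0\cup\Pi(K)\cup\gamma(Z)$. Since $n+3<2n$, a small Hamiltonian isotopy supported near it makes it empty. After this, $L_1$ coincides with the graph of $dF$ near $\Pi(Z)$.

Let $K'$ be the union of $K$ with thin neighborhoods of the disks $D_i$, with corners rounded. If these neighborhoods are thin enough, (b) holds. We may choose them so that $N'$ is obtained from $N$ by attaching, along the side, the products with $[-\delta,\delta]$ of two-handles attached along the $\ell_i$. This does not change the relative homology. By Lemma 3.1.4 and van Kampen's theorem, $N'$ and $N'_\pm$ are simply connected. ∎

### 4.3. Removing an acyclic block

The $h$-cobordism theorem gives no bound on the derivative of the function it produces, so its graph could run into other sheets of $L_1$. We avoid this by flattening $F$ first. This is possible because $\Theta$ lies on a single level.

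**Lemma 4.3.1.** *In the situation of Lemma 4.2.1, suppose that $H_*(F;\mathbb Z)=0$. There is a Hamiltonian isotopy, equal to the identity near $(L_0\cap L_1)\setminus\Theta$, that moves $L_1$ to a Lagrangian meeting $L_0$ exactly in $(L_0\cap L_1)\setminus\Theta$.*

*Proof.* For $\eta>0$, let $\mathcal O$ be the set of covectors over the interior of $K'$ lying within distance $\eta$ of $\Pi(K')$ in their fiber. The fibers of $\mathcal O$ are convex. For small $\eta$, part (b) of Lemma 4.2.1 shows that $L_1\cap\mathcal O$ is the graph of $dF$.

It suffices to find a function $G$ on $K'$ without critical points, equal to $F$ near $\partial K'$, such that $dG$ takes values in $\mathcal O$. Indeed, pull back $G-F$ to $T^*K'$ and cut it off inside $\mathcal O$. Its flow moves the graph of $dF$ to the graph of $dG$, and fixes the rest of $L_1$.

Fix a product collar of the side of a block, on which $F$ is one coordinate. Let $\kappa$ be a cutoff function of the collar coordinate, equal to $0$ near the side and to $1$ outside the collar. For small $\tau,\delta>0$, put $\delta'=\tau\delta/4$. For every $\epsilon\in(0,1)$ there is a function $\lambda:\mathbb R\to\mathbb R$ with
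$$\lambda(t)=\epsilon t\ \ (|t|\le\delta'),\qquad \lambda(t)=t\ \ (|t|\ge\delta),\qquad 0<\lambda'\le1+\tau .$$
Set $G_1=F+\kappa\,(\lambda(F)-F)$, and $G_1=F$ where $|F|\ge\delta$. Then
$$dG_1=\big(1+\kappa(\lambda'(F)-1)\big)\,dF+(\lambda(F)-F)\,d\kappa .$$
The coefficient of $dF$ lies in $(0,1+\tau]$, and the second term is bounded by $\delta|d\kappa|$. So for small $\tau$ and $\delta$, the form $dG_1$ takes values in $\mathcal O$, for every $\epsilon$. On the collar, $dF$ and $d\kappa$ are independent wherever $d\kappa\ne0$. Hence the critical set of $G_1$ is $\Theta$.

Let $N''$ be the part of the block where $|F|\le\delta'$, with the collar removed. On $N''$ we have $G_1=\epsilon F$. The cobordism $N''$ is diffeomorphic to $N'$. It is simply connected, its ends are simply connected, its relative homology vanishes, and its side is a product. By the relative $h$-cobordism theorem [Sm], [Mi], there is a function $F''$ on $N''$ without critical points and equal to $F$ near $\partial N''$.

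Define $G=\epsilon F''$ on $N''$, and $G=G_1$ elsewhere. The function $F''$ does not depend on $\epsilon$. So for small $\epsilon$ we have $|dG|<\eta$ on $N''$, and $G$ is as required. ∎

### 4.4. The upper bound

**Theorem 4.4.1.** *Let $L$ be a closed simply connected anomalous Lagrangian of dimension $n\ge7$ in any symplectic manifold. There is a compactly supported Hamiltonian diffeomorphism $\varphi$ such that $\varphi(L)$ meets $L$ transversally in exactly $b_*(L;\mathbb Z_2)$ points.*

*Proof.* Let $f$ be the function of Proposition 3.2.1, rescaled so that the graph $L_1$ of $df$ lies in a Weinstein neighborhood of $L_0=L$. The Hamiltonian isotopy through the graphs of $t\,df$ fixes the critical set of $f$ pointwise. So Assumption 4.1.1 holds for each graph $\Theta$ in this set.

Fix one such $\Theta$, with base $(g,\nu)$ and sign system $\chi$. The bundle $\nu$ has rank $n-3\ge4$, and its base retracts to a graph. It therefore has a subbundle $E$ of rank two with $o(E)\cong\chi$, and the complement $E'$ has rank at least two. By Lemma 4.1.2 we may take $E$ to be the negative bundle. Then Remark 3.1.2 (b) gives
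$$H_*(F;\mathbb Z)\cong H_{*-2}(g;\chi)=0 .$$
Lemmas 4.2.1 and 4.3.1 now remove $\Theta$ from the intersection.

All of these isotopies are the identity near the other components of $L_0\cap L_1$. So Assumption 4.1.1 continues to hold for the remaining graphs, and we remove them in turn. The non-degenerate critical points of $f$ remain, and these are $b_*(L;\mathbb Z_2)$ transverse intersection points. ∎

*Proof of Theorem 1.1 (b).* The inequality $\operatorname{int}(L)\ge b_*(L;\mathbb Z_2)$ is Floer's theorem [F1], whose proof needs only that $\omega$ vanish on $\pi_2(M,L)$. The reverse inequality is Theorem 4.4.1. ∎

## 5. Examples

In this section we construct anomalous Lagrangians satisfying Floer's original hypothesis $\pi_2(M,L)=0$.

### 5.1. Lagrangians in projective manifolds

**Proposition 5.1.1.** *Let $L$ be a closed manifold of dimension $n\ge3$ such that $TL\otimes\mathbb C$ is stably trivial. Then $L$ embeds as a Lagrangian in a closed projective manifold $M$ with $\pi_2(M)=0$.*

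*Proof.* Let $C$ be an elliptic curve with Weierstrass function $\wp$, and give $C^N$ the product of flat Kähler forms. Use $\wp$ as a local coordinate on each factor, over a neighborhood of a real interval $I$ of regular values. In these coordinates $I^N$ is a product of curves, and so is Lagrangian.

For large $N$, embed $L$ real-analytically in $I^N$. Its complexified normal bundle is trivial. A real-analytic trivialization and tubular neighborhood define a real-analytic map to $\mathbb C^{N-n}$, which extends to a holomorphic submersion $\Phi$ on a neighborhood of $L$ in $\mathbb C^N$. The zero set of $\Phi$ is a complex $n$-manifold containing $L$ as a Lagrangian.

Compact subsets of $\mathbb R^N$ are polynomially convex. By the Oka–Weil theorem, $\Phi$ can be approximated near $L$ by polynomials. Polynomials in the functions $\wp$ are sections of a very ample line bundle on $C^N$. After a generic small perturbation, these $N-n$ sections cut out a smooth complete intersection $M$. By the Lefschetz theorem, $\pi_2(M)=\pi_2(C^N)=0$.

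Near $L$, the manifold $M$ is a $C^\infty$-small deformation of $\Phi^{-1}(0)$. The two Kähler forms differ by the differential of a small one-form, so Moser's argument carries $L$ to a Lagrangian in $M$. ∎

### 5.2. Lagrangians with four intersection points

*Proof of Corollary 1.2.* Let $Y$ be the non-trivial linear $S^{n-2}$-bundle over $S^2$. It is simply connected, $b_*(Y;\mathbb Z_2)=4$, and $w_2$ is non-zero on a section. Its stable tangent bundle is pulled back from a real bundle on $S^2$, and so has stably trivial complexification.

Let $X$ be any closed, simply connected, stably parallelizable $\mathbb Z_2$-homology $n$-sphere, and put $L=Y\#X$. Then $b_*(L;\mathbb Z_2)=4$ and $TL\otimes\mathbb C$ is stably trivial. Embed $L$ in $M$ by Proposition 5.1.1. Since $\pi_2(M)=0$ and $\pi_1(L)=0$, we have $\pi_2(M,L)=0$, and $L$ is anomalous. By Theorem 4.4.1, some Hamiltonian image of $L$ meets $L$ transversally in four points.

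It remains to choose $X$. Let $P=S^2\cup_pe^3$ be the Moore complex. The boundary of a regular neighborhood of $P$ in $\mathbb R^{n+1}$ is simply connected and stably parallelizable. By Alexander duality, its reduced homology below the top degree is $\mathbb Z_p$ in degrees $2$ and $n-3$, and zero otherwise. Taking $X$ to be the connected sum of $r$ copies gives $b_*(L;\mathbb Z_p)=4+4r$.

If $n\ge6r+2$, take instead $X$ to be the boundary of a regular neighborhood of the product $P^r$ in $\mathbb R^{n+1}$. Since $P^r$ is $\mathbb Z_2$-acyclic, $X$ is again a $\mathbb Z_2$-homology sphere. The map $X\to P^r$ is $(n-3r)$-connected, so $X$ is simply connected and the map is injective on cohomology in degree $2r$. The product of the $r$ degree-two classes of $P^r$ is therefore non-zero in $H^{2r}(X;\mathbb Z_p)$, and so also in $H^{2r}(L;\mathbb Z_p)$. By Lusternik–Schnirelmann theory, every smooth function on $L$ has more than $r$ critical points. ∎

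**Remark 5.2.1.** (Exact examples) Every closed simply connected non-spin manifold $L$ of dimension $n\ge7$ is an anomalous exact Lagrangian in some Weinstein manifold. Lift a sphere on which $w_2\ne0$ to the unit cotangent bundle. The first Chern class of the contact structure vanishes on this sphere. By the $h$-principle for subcritical isotropic embeddings [CE], it is homotopic to an embedded isotropic sphere with trivial symplectic normal bundle. Attach a Weinstein three-handle along this sphere and complete. In the resulting manifold, $\operatorname{int}(L)=b_*(L;\mathbb Z_2)$. In $T^*L$ itself, by contrast, $\operatorname{int}(L)=\operatorname{Mor}(L)$. So a single subcritical handle can change the minimal intersection number by an arbitrarily large amount.

## References

[CE] K. Cieliebak and Y. Eliashberg, *From Stein to Weinstein and back*, AMS Colloquium Publications 59, 2012.

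[Co] C. Conley, *Isolated invariant sets and the Morse index*, CBMS Regional Conference Series 38, 1978.

[EEMS] T. Ekholm, Y. Eliashberg, E. Murphy and I. Smith, *Constructing exact Lagrangian immersions with few double points*, Geom. Funct. Anal. 23 (2013).

[EG] Y. Eliashberg and M. Gromov, *Lagrangian intersection theory: finite-dimensional approach*, Amer. Math. Soc. Transl. Ser. 2, 186 (1998).

[EM] Y. Eliashberg and N. Mishachev, *Introduction to the h-principle*, Graduate Studies in Mathematics 48, 2002.

[F1] A. Floer, *Morse theory for Lagrangian intersections*, J. Differential Geom. 28 (1988).

[F2] A. Floer, *Cuplength estimates on Lagrangian intersections*, Comm. Pure Appl. Math. 42 (1989).

[FOOO] K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, *Lagrangian intersection Floer theory: anomaly and obstruction*, AMS/IP Studies in Advanced Mathematics 46, 2009.

[Gr] M. Gromov, *Partial differential relations*, Springer, 1986.

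[HP] A. Hirschi and N. Porcelli, *Lagrangian intersections and cuplength in generalised cohomology theories*, preprint, 2022.

[Ho] H. Hofer, *Lusternik–Schnirelman-theory for Lagrangian intersections*, Ann. Inst. H. Poincaré Anal. Non Linéaire 5 (1988).

[LS] F. Laudenbach and J.-C. Sikorav, *Persistance d'intersection avec la section nulle au cours d'une isotopie hamiltonienne dans un fibré cotangent*, Invent. Math. 82 (1985).

[Le] J. A. Lees, *On the classification of Lagrange immersions*, Duke Math. J. 43 (1976).

[Mi] J. Milnor, *Lectures on the h-cobordism theorem*, Princeton University Press, 1965.

[Po] M. Poźniak, *Floer homology, Novikov rings and clean intersections*, Amer. Math. Soc. Transl. Ser. 2, 196 (1999).

[Re] S. Rezchikov, *Floer homology via twisted loop spaces*, preprint, 2019.

[Sa] D. Salamon, *Morse theory, the Conley index and Floer homology*, Bull. London Math. Soc. 22 (1990).

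[Sch] F. Schmäschke, *Floer homology of Lagrangians in clean intersection*, preprint, 2016.

[Sm] S. Smale, *On the structure of manifolds*, Amer. J. Math. 84 (1962).

[WW] K. Wehrheim and C. Woodward, *Orientations for pseudoholomorphic quilts*, arXiv:1503.07803.

[Za] F. Zapolsky, *The Lagrangian Floer-quantum-PSS package and canonical orientations in Floer theory*, preprint, 2015.
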